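\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Mthm}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\Wu}{\mathcal W^{\rm uu}}
\newcommand{\Ws}{\mathcal W^{\rm ss}}
\newcommand{\du}{d^{\rm uu}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hu}{h^{\rm u}}
\newcommand{\hs}{h^{\rm s}}
\newcommand{\chic}{\chi^{\rm c}}
\newcommand{\phic}{\varphi^{\rm c}}
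\newcommand{\e}{\varepsilon}
\newcommand{\PH}{\mathrm{PH}^1_{{\rm c}=1}(M)}
\newcommand{\BM}{\mathrm{BM}^1(M)}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\gr}{gr}

\title[An entropy gap]{An entropy gap for partially hyperbolic diffeomorphisms with minimal strong foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $C^1$ partially hyperbolic diffeomorphisms with a one-dimensional center whose two strong foliations are minimal, and we prove a dichotomy. Either the dynamics on center curves is equicontinuous and all center exponents vanish, or the points with small center exponent carry strictly less than the full topological entropy. In the second case there are one or two ergodic measures of maximal entropy. They are hyperbolic, and they are the only limits of ergodic measures whose entropies tend to the maximum. Neither dynamical coherence nor blenders are assumed.

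For the class studied by D\'iaz, Gelfert, and Zhang, this shows that the zero level set of the center exponent never has full entropy, which they left open, and it locates the maxima of the entropy spectrum. The results apply to the dynamically incoherent examples in that class and to an open and dense set of robustly transitive nonhyperbolic diffeomorphisms with a one-dimensional center.
\end{abstract}

\maketitle

\section{Introduction}

A robustly transitive partially hyperbolic diffeomorphism may have many orbits with a vanishing Lyapunov exponent, and these orbits may have positive entropy. Can they carry \emph{all} of the entropy? We show that, when the center is one-dimensional and the strong foliations are minimal, this happens only if there is no hyperbolicity at all in the center.

Let $M$ be a closed connected manifold. Denote by $\PH$ the set of $C^1$ diffeomorphisms with a partially hyperbolic splitting $TM=E^{\rm ss}\oplus E^{\rm c}\oplus E^{\rm uu}$ into nontrivial bundles, with $\dim E^{\rm c}=1$. For such a map $f$, write
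\[
\phic(x)=\log\|Df|_{E^{\rm c}(x)}\|,\qquad
\varphi_n(x)=\log\|Df^n|_{E^{\rm c}(x)}\|,\qquad
\chic(\mu)=\int\phic\,d\mu .
\]
The level sets of the center exponent and the corresponding suprema of entropies are
\[
\cL(\alpha)=\Big\{x\colon \lim_{n\to\pm\infty}\frac{\varphi_n(x)}n=\alpha\Big\},\qquad
\cH(\alpha)=\sup\{h_\mu(f)\colon \mu\text{ ergodic},\ \chic(\mu)=\alpha\}.
\]
The entropy $\htop(f,Y)$ of a subset $Y\subset M$ is the one of Bowen \cite{B73}.

D\'iaz, Gelfert, and Zhang \cite{DGZ} study the open class $\BM$ of maps that have minimal strong foliations and blender-horseshoes of both types. Their main theorem says that the entropy spectrum $\alpha\mapsto\htop(f,\cL(\alpha))$ is continuous, and that its value at zero is positive and equal to both one-sided limits of $\cH$. Together with Rams, they later proved that this value is $\cH(0)$ \cite[Corollary B]{DGRZ}. Whether it is smaller than $\htop(f)$ is left open in \cite[Remark 2.4]{DGZ}. We settle this for the whole class. Below, $\hu(f)$ and $\hs(f)$ are the growth rates of strong unstable and strong stable disks, see Section \ref{ss.context}.

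\begin{Mthm}
Let $f\in\BM$. Then
\begin{equation}\label{e.main}
0<\htop(f,\cL(0))=\lim_{\alpha\to0}\cH(\alpha)<\htop(f).
\end{equation}
The function $\alpha\mapsto\htop(f,\cL(\alpha))$ takes the value $\htop(f)$ at exactly one point if $\hu(f)\ne\hs(f)$. It does so at exactly two points, one on each side of zero, if $\hu(f)=\hs(f)$.

Moreover, the inequality $\htop(f,\cL(0))<\htop(f)$ and the description of the maxima hold for every $f\in\PH$ whose strong foliations are minimal and for which $\cL(0)\neq M$.
\end{Mthm}

The first inequality and the equality in \eqref{e.main} are quoted from \cite{DGZ}. Everything else follows from Theorems \ref{t.A} and \ref{t.B} below, whose proofs do not use that paper.

When $\hu(f)=\hs(f)$, gaps of this kind were known for maps with a suitable center foliation, where they come from the invariance principle. Here there may be no center foliation, and $f$ is only $C^1$. We replace the invariance principle by a count of orbit segments.

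\section{Statement of results and context}

We fix the hypotheses in Section \ref{ss.context} and state the results in Section \ref{ss.results}. Section \ref{ss.earlier} compares them with earlier work, and Section \ref{ss.idea} explains the mechanism of the proof.

\subsection{Context}\label{ss.context}

Our only standing hypothesis on $f\in\PH$ is
\begin{itemize}
\item[(M)] every leaf of the strong foliations $\Ws$ and $\Wu$ is dense in $M$.
\end{itemize}
The maps in $\BM$ satisfy (M) and, in addition, have iterates with a stable and with an unstable blender-horseshoe. In particular, they have hyperbolic periodic points, so $\cL(0)\neq M$.

A \emph{center curve} is a compact $C^1$ arc $\gamma$ tangent to $E^{\rm c}$, and $|\gamma|$ is its length. By Peano's theorem, every point is the midpoint of center curves of any length. We never need these curves to be unique.

\begin{definition}[Sensitivity]\label{d.sens}
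The map $f$ is \emph{forward sensitive} if there is $\rho>0$ such that there are arbitrarily short center curves having a forward iterate of length greater than $\rho$. It is \emph{backward sensitive} if $f^{-1}$ is forward sensitive. Its center is \emph{equicontinuous} if it is neither.
\end{definition}

Fix a small $\e>0$ and call \emph{plaque} a closed ball of radius $\e$ in a leaf of $\Wu$. For a subset $Y$ of a plaque, let $N_n(Y)$ be the least number of plaques needed to cover $f^n(Y)$. Put
\[
\hu(f)=\limsup_{n\to\infty}\frac1n\log\sup_{\Delta\text{ plaque}}N_n(\Delta),
\qquad \hs(f)=\hu(f^{-1}).
\]
These numbers do not depend on $\e$; compare the unstable entropy of \cite{HHW}. We abbreviate ``measure of maximal entropy'' to \emph{mme}.

\subsection{Results}\label{ss.results}

\begin{maintheorem}[Entropy gap]\label{t.A}
Let $f\in\PH$ satisfy {\rm(M)}. Exactly one of the following holds.
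\begin{enumerate}
\item[(I)] The center is equicontinuous, and $\varphi_n/n\to0$ uniformly on $M$ as $n\to\pm\infty$. In particular, $\cL(0)=M$.
\item[(II)] There is $c>0$ such that
\[
\htop\Big(f,\Big\{x\colon\limsup_{n\to+\infty}\frac{|\varphi_n(x)|}{n}\le c\Big\}\Big)\le\htop(f)-c .
\]
In particular, every ergodic measure $\nu$ with $h_\nu(f)>\htop(f)-c$ satisfies $|\chic(\nu)|>c$.
\end{enumerate}
\end{maintheorem}

Thus a single point outside $\cL(0)$, for instance a hyperbolic periodic point, forces the gap.

\begin{maintheorem}[The top of the spectrum]\label{t.B}
Let $f\in\PH$ satisfy {\rm(M)} and $\cL(0)\ne M$.
\begin{enumerate}
\item There are one or two ergodic mme's. At most one, $\mu^-$, has a negative center exponent, at most one, $\mu^+$, has a positive center exponent, and there are no others.
\item If $\nu_j$ are ergodic, $\chic(\nu_j)\le0$, and $h_{\nu_j}(f)\to\htop(f)$, then $\mu^-$ exists and $\nu_j\to\mu^-$ in the weak$\ast$ topology. The analogous assertion holds for $\chic(\nu_j)\ge0$ and $\mu^+$.
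\item $\htop(f,\cL(\alpha))=\htop(f)$ if and only if $\alpha$ is the center exponent of an ergodic mme.
\item $\mu^-$ exists if and only if $\hu(f)=\htop(f)$, and $\mu^+$ exists if and only if $\hs(f)=\htop(f)$. Hence both exist if and only if $\hu(f)=\hs(f)$.
\end{enumerate}
\end{maintheorem}

The next result uses the notion of strong positive recurrence of Buzzi, Crovisier, and Sarig \cite{BCS}, recalled in Section \ref{s.cor}.

\begin{maincorollary}[Exponential mixing]\label{c.C}
Under the hypotheses of Theorem \ref{t.B}, $f$ is strongly positively recurrent. If $Df$ is H\"older continuous, then every ergodic mme has exponential decay of correlations for H\"older observables.
\end{maincorollary}

Let $\mathrm{RT}^1(M)\subset\PH$ be the open set of robustly transitive maps having saddles of different indices.

\begin{maincorollary}[Robustly transitive maps]\label{c.D}
Alternative {\rm(II)} and the conclusions of Theorem \ref{t.B} and Corollary \ref{c.C} hold on a $C^1$-open and dense subset of $\mathrm{RT}^1(M)$.
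\end{maincorollary}

\begin{remark}[Shapes of the spectrum]
Five possible graphs of the spectrum for $f\in\BM$ are drawn in \cite[Figure 1]{DGZ}. Theorem \ref{t.A} excludes (d) and (e), where the value at zero is maximal. Theorem \ref{t.B} excludes (b), which had been ruled out for $C^2$ maps. The results apply to the dynamically incoherent examples from \cite{BGHP} that lie in $\BM$. For these, \cite[Remark 2.5]{DGZ} records that nothing was known about the hyperbolicity or the uniqueness of mme's.
\end{remark}

\begin{remark}[Sharpness and limitations]
Alternative (I) occurs for the time-one map of the geodesic flow of a closed hyperbolic surface. Hypothesis (M) cannot simply be dropped. Indeed, take the product of an Anosov map with a circle diffeomorphism near the identity that has one fixed point with derivative $1$ and another that is hyperbolic. Then $\cL(0)\neq M$, but $\cL(0)$ has full entropy. We do not decide whether one minimal foliation suffices, nor whether the spectrum is continuous at zero without blenders.
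\end{remark}

\subsection{Earlier work}\label{ss.earlier}

For accessible maps with compact one-dimensional center leaves, Rodriguez Hertz, Rodriguez Hertz, Tahzibi, and Ures \cite{RRTU} proved that either the map is of rotation type or all its mme's are hyperbolic. In the latter case, Tahzibi and Yang \cite{TY} showed that measures of high entropy have exponents bounded away from zero. A $C^1$ version for circle bundles is due to Gan, Tong, and Yang \cite{GTY}. For flow-type maps, the corresponding dichotomy is due to Buzzi, Fisher, and Tahzibi \cite{BFT} and to Crovisier and Poletti \cite{CPol}. These works are the models for Theorem \ref{t.A}. They rely on the center foliation and on versions of the invariance principle \cite{AV}, and some of them do not need (M). Maps derived from Anosov are treated in \cite{U,BFSV}.

Without a center foliation, the previous results assume that one sign of the exponent dominates. Climenhaga and Thompson \cite[Theorem 9.1]{CT} prove uniqueness of the mme under (M), provided that the suprema of the entropy over $\{\chic\le0\}$ and over $\{\chic\ge0\}$ are different. Mongez and Pacifico \cite{MP1,MP2} obtain uniqueness or finiteness when $\hu(f)\ne\hs(f)$, in which case the gap follows from the difference of the two rates. The main new case here is $\hu(f)=\hs(f)$.

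\subsection{Concatenation with an escape}\label{ss.idea}

Call an orbit segment \emph{backward stable} if it is followed by a center curve that stays short and has a definite length at the final time. By minimality, such segments can be concatenated with bounded gaps. This is the specification property, used in a similar way in \cite{CT,DGZ}.

Suppose that all the segments start in one plaque $\Delta$. If $f$ is forward sensitive, each gap can be chosen so that the orbit leaves the company of \emph{every} orbit of $\Delta$. These escapes mark the ends of the segments, so a concatenation can be decoded. The argument behind McMillan's inequality for uniquely decodable codes \cite{McM} then gives
\[
\sum_{n\ge0}e^{-n\htop(f)}\card\{\text{separated backward stable segments of length $n$ from }\Delta\}<\infty .
\]
So long backward stable segments are rare among those that start in a given plaque. Symmetrically, long forward stable segments are rare among those that end in a given strong stable disk.

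On the other hand, every segment is a backward stable one followed by a forward stable one. Hence every orbit meets one of the two rare events frequently. Orbits with exponent near zero are shadowed from few strong unstable disks and also from few strong stable disks. They therefore lose entropy whichever event they meet.

\subsection{Organization of the paper}

Section \ref{s.stable} introduces stable segments, and Section \ref{s.concat} concatenates and counts them. Section \ref{s.thin} turns these counts into a loss of entropy. Theorems \ref{t.A} and \ref{t.B} are proved in Sections \ref{s.A} and \ref{s.B}, and the remaining statements in Section \ref{s.cor}. Appendix \ref{app} lists the standard facts about entropy that we use.

\section{Center curves and stable orbit segments}\label{s.stable}

From now on, $f\in\PH$ satisfies (M) and $h=\htop(f)$. Let
\[
d_n(x,y)=\max_{0\le j\le n}d(f^j(x),f^j(y)),
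\]
and let $s_n(Y,\sigma)$ be the largest cardinality of a subset of $Y$ whose points are at mutual $d_n$-distance greater than $\sigma$. All balls are closed. We write $\Wu(x,r)$ for the ball of radius $r$ in the leaf distance $\du$, and $\Wu(Y,r)=\bigcup_{x\in Y}\Wu(x,r)$. The notation for $\Ws$ is analogous.

\subsection{Choice of quantifiers}

We use a metric in which $f$ contracts $E^{\rm ss}$, $f^{-1}$ contracts $E^{\rm uu}$, and the three bundles are almost orthogonal (see \cite{G}). Fix $K>1$ with $\|Df^{\pm1}\|\le K$. In small charts, center curves and local strong leaves are graphs of small slope over three almost orthogonal subspaces. Hence there are $\e_0>0$ and $C_0\geq1$ with the following properties.
\begin{itemize}
\item[(G1)] If $\du(x,y)\le\e_0$, then $\du(x,y)\le2d(x,y)$. A leaf ball of radius $r\le\e_0$ contains at most $C_0$ points at mutual leaf distance greater than $r$. The same holds for $\Ws$.
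\item[(G2)] Let $p_1,p_2$ be the endpoints of a center curve of length $\ell\le\e_0$, and let $z_1,z_2$ lie on one strong leaf at leaf distance at most $\e_0$. Then $d(p_1,z_1)+d(p_2,z_2)\ge\ell/2$.
\item[(G3)] If $\gamma$ is a center curve of length $\ell\le\e_0$, then each of the sets $\Ws(\Wu(\gamma,\ell),\ell)$ and $\Wu(\Ws(\gamma,\ell),\ell)$ contains the ball of radius $\ell/10$ about the midpoint of $\gamma$.
\end{itemize}
For (G3), note that the three successive displacements define a continuous map on a cube which, after rescaling, is uniformly close to the identity, and apply Brouwer's theorem. By (M) and compactness, we also have:
\begin{itemize}
\item[(G4)] For every $\kappa>0$ there is $R>0$ such that every ball of radius $R$ in a strong leaf meets every ball of radius $\kappa$ in $M$.
\end{itemize}

Fix $\rho\in(0,\e_0/(10K))$ small enough to serve in Definition \ref{d.sens} for each direction of time in which $f$ is sensitive. Put
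\[
\e=\rho/100,\qquad \delta=\e/100 .
\]
Plaques have this radius $\e$. Induction with (G1) gives
\begin{equation}\label{e.leaf}
\du(x,y)\le\e_0,\quad d_n(x,y)\le a\le2\rho
\quad\Longrightarrow\quad \du(f^n(x),f^n(y))\le2a .
\end{equation}
So if a subset of a plaque has $d_n$-diameter at most $\e/2$, its image under $f^n$ lies in one plaque. Consequently, for every subset $Y$ of a plaque,
\begin{equation}\label{e.Ns}
N_n(Y)\le s_n(Y,\e/4).
\end{equation}

Call $\sigma>0$ \emph{$\theta$-fine} if $|\phic(x)-\phic(y)|\le\theta$ whenever $d(x,y)\le\sigma$. If $\sigma$ is $\theta$-fine and a center curve $\gamma\ni x$ satisfies $|f^j(\gamma)|\le\sigma$ for $0\le j<n$, then
\begin{equation}\label{e.dist}
e^{\varphi_n(x)-n\theta}\le\frac{|f^n(\gamma)|}{|\gamma|}\le e^{\varphi_n(x)+n\theta}.
\end{equation}

All these choices are symmetric in $f$ and $f^{-1}$. Every statement below therefore has a version for $f^{-1}$.

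\subsection{Stable segments}

\begin{definition}
Let $0<r\le a\le\delta$ and $n\ge0$. A center curve $\gamma$ \emph{follows} $x$ if $f^j(\gamma)\subset B(f^j(x),a)$ for $0\le j\le n$. Let
\begin{align*}
\cU_n(r,a)&=\{x\colon\text{some }\gamma\text{ following $x$ has }|f^n(\gamma)|\ge r\},\\
\cS_n(r,a)&=\{x\colon\text{some }\gamma\text{ following $x$ has }|\gamma|\ge r\}.
\end{align*}
The corresponding orbit segments are called \emph{backward stable} and \emph{forward stable}, respectively.
\end{definition}

Note that $f^n(\cS_n(r,a))$ is the set $\cU_n(r,a)$ of the map $f^{-1}$.

\begin{lemma}[Splitting a segment]\label{l.split}
For all $x\in M$, $n\ge0$, and $a\in(0,\delta]$ there is $k\in\{0,\dots,n\}$ such that $x\in\cU_k(a,a)$ and $f^k(x)\in\cS_{n-k}(a,a)$.
\end{lemma}

\begin{proof}
Take a center curve $\gamma$ of length $a$ starting at $x$. Shorten it, keeping $x$, until $\max_{0\le j\le n}|f^j(\gamma)|=a$. Let $k$ attain this maximum.
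\end{proof}

\begin{lemma}[Absence of sensitivity]\label{l.nosens}
Suppose that $f$ is not forward sensitive. Then there is $r\le\delta/2$ such that $\cS_n(r,\delta/2)=M$ for all $n$. Moreover, $\limsup_{n\to\infty}\frac1n\max_M\varphi_n\le0$.
\end{lemma}

\begin{proof}
For every $\sigma>0$ there is $r\in(0,\sigma]$ such that all forward iterates of center curves of length $r$ have length at most $\sigma$. Taking $\sigma=\delta/2$ gives the first assertion. Taking $\sigma$ to be $\theta$-fine, \eqref{e.dist} gives $\varphi_n\le n\theta+\log(\sigma/r)$, and $\theta>0$ is arbitrary.
\end{proof}

\section{Concatenation of stable segments}\label{s.concat}

In this section we prove the summability announced in Section \ref{ss.idea}, see Proposition \ref{p.count}. We first use minimality to spread sensitivity over the manifold.

\begin{lemma}[Escape from a strong unstable disk]\label{l.escape}
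Suppose that $f$ is forward sensitive. For every $\kappa_0>0$ there are $t\ge1$ and $\kappa>0$ with the following property. For every ball $B\subset M$ of radius $\kappa_0$ and every disk $Z=\Wu(z_0,3\e)$, there is a ball $B'\subset B$ of radius $\kappa$ such that
\[
d_t(w,z)>2\e\quad\text{for all }w\in B'\text{ and }z\in Z .
\]
\end{lemma}

\begin{proof}
Take $R$ from (G4) for the radius $\kappa_0/4$. Take $t_0$ such that $f^{t_0}$ shrinks strong stable distances at most $R+1$ to at most $\e$. Let $\kappa_1=\min\{\kappa_0/4,\e K^{-t_0}\}$. By continuity of $\Ws$, there is $\kappa_2>0$ such that, whenever $d(p_1,p_2)\le\kappa_2$, every point of $\Ws(p_1,R)$ is within $\kappa_1$ of $\Ws(p_2,R+1)$.

By sensitivity, some center curve $\beta$ with $|\beta|<\min\{\kappa_2,\rho K^{-t_0}\}$ has a forward iterate longer than $\rho$. After shortening $\beta$, there is $t$ such that
\[
|f^j(\beta)|\le\rho\quad(0\le j\le t),\qquad |f^t(\beta)|=\rho .
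\]
Necessarily $t>t_0$. Let $p_1,p_2$ be the endpoints of $\beta$. None of these choices depends on $B$ or $Z$.

Choose $w_1\in\Ws(p_1,R)$ within $\kappa_0/4$ of the center of $B$, and $w_2\in\Ws(p_2,R+1)$ within $\kappa_1$ of $w_1$. For $j\le t_0$ we have $d(f^j(w_1),f^j(w_2))\le\e$. For $j\ge t_0$ we have $d(f^j(w_i),f^j(p_i))\le\e$. Hence $d_t(w_1,w_2)\le\rho+2\e$.

Suppose that there are $z_1,z_2\in Z$ with $d_t(w_i,z_i)\le3\e$ for $i=1,2$. Then $d_t(z_1,z_2)\le\rho+8\e\le2\rho$, so \eqref{e.leaf} gives $\du(f^t(z_1),f^t(z_2))\le4\rho\le\e_0$. Applying (G2) to $f^t(\beta)$, we get
\[
\rho/2\le d(f^t(p_1),f^t(z_1))+d(f^t(p_2),f^t(z_2))\le8\e,
\]
which is false. So one of the points $w_i$ satisfies $d_t(w_i,z)>3\e$ for all $z\in Z$. Let $B'$ be the ball about it of radius $\kappa=\min\{\kappa_0/4,\e K^{-t}\}$.
\end{proof}

\begin{proposition}[Concatenation with an escape]\label{p.concat}
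For $0<r\le a\le\delta$ there is $T=T(r,a)\ge1$ with the following property. Given $x_i\in\cU_{n_i}(r,a)$ for $1\le i\le\ell$, put $t_i=\sum_{j<i}(n_j+T)$. Then there is $y\in M$ such that
\begin{enumerate}
\item[(i)] $d_{n_i}(f^{t_i}(y),x_i)\le6a$ for every $i$.
\end{enumerate}
If $f$ is forward sensitive and all the $x_i$ lie in a plaque $\Delta$, then $y$ can be chosen so that also
\begin{enumerate}
\item[(ii)] $d_{n_i+T}(f^{t_i}(y),x')>\e-4\delta$ for every $i$ and every $x'\in\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $f$ is forward sensitive, take $t$ and $\kappa$ from Lemma \ref{l.escape} with $\kappa_0=r/10$. Otherwise put $t=1$ and $\kappa=r/10$. By (G4), there is $T\ge t$ such that $f^{-T}(\Ws(p,a))$ meets every ball of radius $\kappa$, for every $p\in M$. We also require that $f^T$ at least halves strong stable distances.

\begin{claim}
For $x\in\cU_n(r,a)$ and $p\in M$ there is $y$ with $d_n(x,y)\le2a$ and $f^{n+T}(y)\in\Ws(p,2a)$. If $f$ is forward sensitive and $\Delta\ni x$ is a plaque, we can also achieve $d_{n+T}(y,x')>\e$ for all $x'\in\Delta$.
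\end{claim}

\begin{proof}
Let $\gamma$ follow $x$, with $|f^n(\gamma)|=r$. By (G3), the set $\Ws(\Wu(f^n(\gamma),r),r)$ contains a ball $B$ of radius $r/10$. In the sensitive case, let $B'\subset B$ be given by Lemma \ref{l.escape} for $Z=\Wu(f^n(x),3\e)$. Otherwise let $B'=B$.

Choose $w\in B'$ with $f^T(w)\in\Ws(p,a)$, and then $v\in\Wu(f^n(\gamma),r)$ with $w\in\Ws(v,r)$. Put $y=f^{-n}(v)$. Since $f^{-1}$ contracts strong unstable leaves, $d_n(x,y)\le a+r\le2a$. Moreover, $f^{n+T}(y)=f^T(v)\in\Ws(p,2a)$.

In the sensitive case, suppose that $x'\in\Delta$ satisfies $d_{n+T}(y,x')\le\e$. Then $d_n(x,x')\le\e+2\delta$, so $f^n(x')\in Z$ by \eqref{e.leaf}. But
\[
d_t(w,f^n(x'))\le d_t(w,v)+d_t(v,f^n(x'))\le\delta+\e<2\e,
\]
contradicting the choice of $B'$.
\end{proof}

Take any point $y_{\ell+1}$. For $i=\ell,\dots,1$, let $y_i$ be given by the claim for $x=x_i$ and $p=y_{i+1}$. Put $y=y_1$. As $f^T$ halves strong stable distances, induction gives $f^{t_i}(y)\in\Ws(y_i,4a)$. So the forward orbits of $f^{t_i}(y)$ and $y_i$ stay within $4a$ of each other, and (i) and (ii) follow.
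\end{proof}

Applying the proposition to $f^{-1}$ shows that (i) also holds, with a suitable $T$, for points $x_i\in\cS_{n_i}(r,a)$.

\begin{proposition}[Counting stable segments]\label{p.count}
For every $r\in(0,\delta]$ there is $C(r)\ge1$ such that:
\begin{enumerate}
\item[(a)] for all $n$, both $s_n(\cU_n(r,\delta),\e/4)$ and $s_n(\cS_n(r,\delta),\e/4)$ are at most $C(r)e^{nh}$;
\item[(b)] if $f$ is forward sensitive, then every plaque $\Delta$ satisfies
\[
\sum_{n\ge0}e^{-nh}\,s_n\big(\Delta\cap\cU_n(r,\delta),\e/4\big)\le C(r).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T=T(r,\delta)$, and note that $\e/4-12\delta>\delta$.

(a) Concatenating $\ell$ segments from a separated set gives
\[
s_n(\cU_n(r,\delta),\e/4)^\ell\le s_{\ell(n+T)}(M,\delta).
\]
Letting $\ell\to\infty$ yields the bound $e^{(n+T)h}$. For $\cS_n$, use $f^{-1}$.

(b) For each $n$, let $Y_n\subset\Delta\cap\cU_n(r,\delta)$ be an $(n,\e/4)$-separated set of maximal cardinality. Fix a residue class $\mathcal N\subset\{0,1,2,\dots\}$ modulo $T$. A \emph{word} is a finite sequence of pairs $(x_i,n_i)$ with $n_i\in\mathcal N$ and $x_i\in Y_{n_i}$. Its \emph{duration} is $\sum_i(n_i+T)$. To each word we assign a point $y$ satisfying (i) and (ii) of Proposition \ref{p.concat}.

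Consider two distinct words of the same duration $\tau$, with points $y$ and $y'$. Neither word is an initial part of the other, so there is a first index $i$ with $(x_i,n_i)\neq(x_i',n_i')$. The time $t_i$ is the same for both words. If $n_i=n_i'$, then (i) gives
\[
d_{n_i}(f^{t_i}(y),f^{t_i}(y'))>\e/4-12\delta>\delta .
\]
Otherwise we may assume $n_i'\ge n_i+T$. Then (i) for $y'$ gives $d_{n_i+T}(f^{t_i}(y'),x_i')\le6\delta$. Since $x_i'\in\Delta$, property (ii) for $y$ yields
\[
d_{n_i+T}(f^{t_i}(y),f^{t_i}(y'))>\e-10\delta>\delta .
\]
In both cases $d_\tau(y,y')>\delta$. So there are at most $s_\tau(M,\delta)$ words of duration $\tau$. For every $b>h$, it follows that
\[
\sum_{\ell\ge1}\Big(\sum_{n\in\mathcal N}e^{-b(n+T)}\card Y_n\Big)^{\ell}
\le\sum_{\tau\ge1}e^{-b\tau}s_\tau(M,\delta)<\infty .
\]
The inner sum is therefore less than $1$. Letting $b\searrow h$ and adding over the $T$ residue classes, we obtain $\sum_ne^{-nh}\card Y_n\le Te^{Th}$.
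\end{proof}

\section{Thin sets and loss of entropy}\label{s.thin}

We now make precise what it means for an event to be rare, and we show that frequent rare events cost entropy. The basic tool is to cover one step at a time: if $f^n(Y)$ is covered by some plaques, then $f^{n+m}(Y)$ is covered by covering the $f^m$-image of the relevant part of each of them.

\subsection{Growth of plaques}

\begin{lemma}[Uniform growth]\label{l.growth}
There is $C_1\ge1$ such that $N_n(\Delta)\le C_1e^{nh}$ for every plaque $\Delta$ and every $n\ge0$.
\end{lemma}

\begin{proof}
If $f$ is not forward sensitive, combine Lemma \ref{l.nosens}, Proposition \ref{p.count}(a), and \eqref{e.Ns}. Otherwise, Lemma \ref{l.split} shows that $\Delta$ is the union of the sets
\[
\Delta\cap\cU_k(\delta,\delta)\cap f^{-k}(\cS_{n-k}(\delta,\delta)),\qquad 0\le k\le n .
\]
By Proposition \ref{p.count}(a), the $k$th set is covered by at most
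\[
s_k(\Delta\cap\cU_k(\delta,\delta),\e/4)\cdot C(\delta)e^{(n-k)h}
\]
sets of $d_n$-diameter at most $\e/2$. Summing over $k$ with Proposition \ref{p.count}(b) gives $N_n(\Delta)\le C(\delta)^2e^{nh}$.
\end{proof}

For $E\subset M$, let $[E]_m$ be the set of points $y$ such that $d_m(x,y)\le\delta/2$ for some $x\in E$.

\begin{definition}[Thin sets]
A set $E\subset M$ is \emph{$(m,\eta)$-thin}, where $m\geq1$, if $N_m([E]_m\cap\Delta)\le\eta e^{mh}$ for every plaque $\Delta$.
\end{definition}

For $r\le\delta/2$, consider the points with many backward stable initial segments,
\[
R(m,J,r)=\big\{x\colon x\in\cU_k(r,\delta/2)\text{ for at least $J$ values }k\in\{0,\dots,m\}\big\}.
\]

\begin{lemma}[Repeated backward stability is rare]\label{l.thin}
Suppose that $f$ is forward sensitive. For all $m,J\ge1$, the set $R(m,J,r)$ is $(m,C_0C_1C(r)/J)$-thin.
\end{lemma}

\begin{proof}
Let $E=R(m,J,r)$. Every point of $[E]_m$ lies in $\cU_k(r,\delta)$ for at least $J$ values $k\le m$. Given a plaque $\Delta$, take a maximal set $Y\subset[E]_m\cap\Delta$ such that the points of $f^m(Y)$ are at mutual leaf distance greater than $\e$. Then $N_m([E]_m\cap\Delta)\le\card Y$.

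By Lemma \ref{l.growth}, the set $f^m(\Delta\cap\cU_k(r,\delta))$ is covered by at most $N_k(\Delta\cap\cU_k(r,\delta))\,C_1e^{(m-k)h}$ plaques. By (G1), each of them contains at most $C_0$ points of $f^m(Y)$. Using \eqref{e.Ns} and Proposition \ref{p.count}(b), we get
\[
J\card Y\le\sum_{k=0}^m\card(Y\cap\cU_k(r,\delta))\le C_0C_1C(r)e^{mh}.\qedhere
\]
\end{proof}

\subsection{Frequent visits to a thin set}

Let $V_n(x,E)=\card\{0\le t<n\colon f^t(x)\in E\}$. For $\omega\in(0,1)$, define $\eta(\omega)\in(0,1)$ by
\[
2C_1\,\eta(\omega)^{\omega}=e^{-1}.
\]
It is essential that $\eta(\omega)$ does not depend on $m$.

\begin{lemma}\label{l.visits}
If $E$ is $(m,\eta(\omega))$-thin, then there is $C>0$ such that, for every plaque $\Delta$ and every $n$,
\[
N_n\big(\{y\in\Delta\colon V_n(y,[E]_m)\ge\omega n-m\}\big)\le Ce^{n(h-1/m)} .
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta(\omega)$. For a point $y$ in this set, some residue class modulo $m$ contains at least $\omega n/m-1$ of its visiting times. Cut $[0,n]$ at the times in this class. This gives at most $n/m$ blocks of length $m$ and at most two shorter blocks. At least $\omega n/m-2$ of the full blocks begin with a visit to $[E]_m$.

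There are at most $m2^{n/m}$ choices of the class and of the set of full blocks that begin with a visit. Fix one choice and cover block by block. Use thinness on the chosen blocks and Lemma \ref{l.growth} on the others. This takes at most $C_1^{n/m+2}\eta^{\omega n/m-2}e^{nh}$ plaques. The total is at most
\[
mC_1^2\eta^{-2}(2C_1\eta^\omega)^{n/m}e^{nh}=mC_1^2\eta^{-2}e^{n(h-1/m)}.\qedhere
\]
\end{proof}

To pass from plaques to the manifold, we consider segments with little center expansion,
\[
A_n(\theta)=\{x\colon\varphi_j(x)\le\theta n\text{ for }0\le j\le n\},\qquad\theta>0 .
\]
The growth rate $\gr(X_n)$ of a sequence of sets $(X_n)_n$ is defined in Appendix \ref{app}.

\begin{lemma}[Shadowing from few plaques]\label{l.shadow}
If $X_n\subset A_n(\theta)$ for all $n$, then
\[
\gr(X_n)\le2\theta\dim M+\limsup_{n\to\infty}\frac1n\log\sup_\Delta N_n([X_n]_n\cap\Delta).
\]
\end{lemma}

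\begin{proof}
Let $\sigma\le\delta/2$ be $\theta$-fine, and put $\ell=\frac\sigma2e^{-2\theta n}$. Fix an $(\ell/10)$-dense subset of $M$ with at most $C\ell^{-\dim M}$ points, where $C$ depends only on $M$.

For $x\in X_n$, take a center curve $\gamma$ of length $\ell$ with midpoint $x$. Induction with \eqref{e.dist} gives $|f^j(\gamma)|\le\sigma/2$ for $0\le j\le n$. By (G3), some point $z$ of the dense set lies in $\Wu(y,\ell)$ for some $y\in\Ws(\gamma,\ell)$. Then $d_n(x,y)\le\sigma$, and $y$ belongs to $[X_n]_n$ and to the plaque centered at $z$.

Every plaque is covered by at most $C'$ leaf balls of radius $\sigma$, where $C'$ depends only on $\sigma$. The $f^{-n}$-image of such a ball has $d_n$-diameter at most $2\sigma$. Therefore
\[
s_n(X_n,4\sigma)\le CC'\ell^{-\dim M}\sup_\Delta N_n([X_n]_n\cap\Delta).
\]
Let $n\to\infty$ and then $\sigma\to0$.
\end{proof}

\begin{proposition}[Loss of entropy]\label{p.loss}
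Let $E$ be $(m,\eta(\omega))$-thin.
\begin{enumerate}
\item[(a)] For every $\theta>0$,
\[
\gr\big(\{x\in A_n(\theta)\colon V_n(x,E)\ge\omega n\}\big)\le h-\frac1m+2\theta\dim M .
\]
\item[(b)] If $E$ is a Borel set and $\nu$ is ergodic with $\chic(\nu)\le0$ and $\nu(E)>\omega$, then $h_\nu(f)\le h-1/m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_n$ be the set in (a). Suppose $x\in X_n$ and $d_n(x,y)\le\delta/2$. Each visit of $x$ to $E$ at a time $t\le n-m$ is a visit of $y$ to $[E]_m$. So $V_n(y,[E]_m)\ge\omega n-m$, and (a) follows from Lemmas \ref{l.visits} and \ref{l.shadow}.

In (b), the ergodic theorem shows that $\nu$-almost every point lies in $X_n$ for all large $n$. Apply (E1) of the appendix and let $\theta\to0$.
\end{proof}

\section{The entropy gap: Proof of Theorem \ref{t.A}}\label{s.A}

The alternatives exclude each other, because under (I) the set in (II) is $M$. If the center is equicontinuous, then Lemma \ref{l.nosens}, applied to $f$ and to $f^{-1}$, gives (I). We assume that $f$ is sensitive in at least one direction and prove (II).

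For $\alpha\in\mathbb R$ and $\theta>0$, let
\[
X_n(\alpha,\theta)=\{x\colon|\varphi_j(x)-j\alpha|\le\theta n\text{ for }0\le j\le n\}.
\]
A bar will denote the objects associated with $f^{-1}$. Since $\overline\varphi_j(f^n(x))=\varphi_{n-j}(x)-\varphi_n(x)$, we have
\begin{equation}\label{e.reverse}
f^n(X_n(\alpha,\theta))\subset\overline X_n(-\alpha,2\theta).
\end{equation}
Let $\eta$ be the smaller of the two constants $\eta(1/4)$ for $f$ and for $f^{-1}$.

\begin{proposition}[Every orbit meets a thin set frequently]\label{p.alt}
There are $m\geq1$, a set $E$ that is $(m,\eta)$-thin for $f$, and a set $\overline E$ that is $(m,\eta)$-thin for $f^{-1}$, such that for all $x\in M$ and $n\ge10m$,
\[
V_n(x,E)\ge n/4\qquad\text{or}\qquad\overline V_n(f^n(x),\overline E)\ge n/4 .
\]
\end{proposition}

\begin{proof}
\textbf{Case (1): $f$ is sensitive in only one direction.} By symmetry, assume that it is forward sensitive. Lemma \ref{l.nosens} for $f^{-1}$ gives $r$ such that $\cU_k(r,\delta/2)=M$ for all $k$. Hence $R(m,m,r)=M$. By Lemma \ref{l.thin}, $M$ is $(m,\eta)$-thin for large $m$. Take $E=M$ and $\overline E=\emptyset$.

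\smallskip
\textbf{Case (2): $f$ is sensitive in both directions.} Let $r=\delta/2$. By Lemma \ref{l.thin}, there is $J$ such that, for every $m$, the sets
\[
E=R(m,J,r)\qquad\text{and}\qquad\overline E=\overline R(m,J,r)
\]
are $(m,\eta)$-thin for $f$ and $f^{-1}$, respectively. Put $I=5J$ and $m=3^I$.

Fix $x$ and $n\ge10m$. For each $t\in\{0,\dots,n-m\}$ and $i\in\{1,\dots,I\}$, apply Lemma \ref{l.split} with $a=r$ to the segment of length $3^i$ starting at $f^t(x)$. One of the two pieces has a length $k\in[3^i/2,3^i]$. If it is the first piece, then $f^t(x)\in\cU_k(r,r)$, and we put a $\rm u$-mark with label $i$ at time $t$. Otherwise $f^{t+3^i}(x)\in\overline\cU_k(r,r)$, and we put an $\rm s$-mark with label $i$ at time $t+3^i$.

In total there are $I(n-m+1)$ marks. The $\rm u$-marks are at times in $[0,n)$ and the $\rm s$-marks are at times in $(0,n]$. Marks of one kind at one time have different labels, so there are at most $I$ of them. Since the intervals $[3^i/2,3^i]$ are disjoint, they also correspond to different values of $k$. Hence a time $t$ has fewer than $J$ $\rm u$-marks unless $f^t(x)\in E$, and fewer than $J$ $\rm s$-marks unless $f^t(x)\in\overline E$. Therefore
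\[
I(n-m+1)\le2Jn+I\big(V_n(x,E)+\overline V_n(f^n(x),\overline E)\big).
\]
The sum of the two numbers of visits is thus at least $3n/5-m\ge n/2$.
\end{proof}

We now finish the proof. Take $\theta=1/(4m\dim M)$ and $X_n=X_n(0,\theta/2)$. Then $X_n\subset A_n(\theta)$, and $f^n(X_n)\subset\overline A_n(\theta)$ by \eqref{e.reverse}. Split $X_n$ into two parts according to Proposition \ref{p.alt}. Apply Proposition \ref{p.loss}(a) for $f$ to the first part, and for $f^{-1}$ to the $f^n$-image of the second part. By (E2),
\[
\gr(X_n)\le h-\frac1m+2\theta\dim M=h-\frac1{2m}.
\]
Let $c=\theta/4$, so that $c\le1/(2m)$. Every point with $\limsup_{n\to+\infty}|\varphi_n(x)|/n\le c$ lies in $X_n$ for all large $n$. Both assertions of (II) now follow from (E1). \qed

\section{Measures of maximal entropy: Proof of Theorem \ref{t.B}}\label{s.B}

Throughout this section, $\cL(0)\ne M$, so alternative (II) holds. By (E4), ergodic mme's exist, and by Theorem \ref{t.A} they are hyperbolic.

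\subsection{Proof of item (1)}

The argument is a variant of Bowen's uniqueness proof \cite{B74}. It begins with a lower bound for the number of typical segments.

\begin{lemma}\label{l.lower}
Let $\mu$ be an ergodic mme with $\chic(\mu)<0$, and let $E$ be a Borel set with $\mu(E)>1/2$. Then $s_m(E,\e/5)\ge\eta(1/2)e^{mh}$ for every $m\ge1$.
\end{lemma}

\begin{proof}
Otherwise, $[E]_m$ is covered by fewer than $\eta(1/2)e^{mh}$ balls of $d_m$-radius $\e/5+\delta/2\le\e/4$. By \eqref{e.leaf}, $E$ is then $(m,\eta(1/2))$-thin. Proposition \ref{p.loss}(b) gives $h_\mu(f)<h$, a contradiction.
\end{proof}

Suppose that $\mu_1\ne\mu_2$ are ergodic mme's with exponents less than $-\theta<0$. Take a continuous function $\psi$ with $\int\psi\,d\mu_1=1$ and $\int\psi\,d\mu_2=0$. Choose a $\theta$-fine number $a\le\delta$ such that $|\psi(x)-\psi(y)|\le1/10$ whenever $d(x,y)\le6a$.

The function $\sup_{j\ge0}(\varphi_j+j\theta)$ is finite almost everywhere for both measures. So, for some $r\le a$, the set
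\[
G=\{x\colon\varphi_j(x)+j\theta\le\log(a/r)\text{ for all }j\ge0\}
\]
has measure greater than $3/4$ for both. By \eqref{e.dist}, $G\subset\cS_n(r,a)$ for all $n$. Let $T$ be the gap for concatenating segments in the sets $\cS_n(r,a)$. Put $\eta=\eta(1/2)$, and fix an integer $Q$ with
\begin{equation}\label{e.Q}
Q\eta^2>e^{2Th}.
\end{equation}

For $n>T$, let $G_1$ be the set of points of $G$ whose $\psi$-average over each of the time intervals $[qn+T,(q+1)n)$, $1\le q<Q$, is at least $9/10$. Let $G_2$ be the set of points of $G$ whose $\psi$-average over $[0,n-T)$ is at most $1/10$. By the ergodic theorem, we can fix $n$ so large that $\mu_i(G_i)>1/2$ for $i=1,2$.

A \emph{block of type $q$}, where $1\le q\le Q$, consists of two segments, each followed by a gap $T$. The first has length $qn$ and starts in a fixed $(qn,\e/5)$-separated subset of $G_1$ of maximal cardinality. The second has length $(Q+1-q)n$ and starts in such a subset of $G_2$ for that length. Every block has duration $\tau=(Q+1)n+2T$. By Lemma \ref{l.lower}, there are at least $Q\eta^2e^{(Q+1)nh}$ blocks.

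We claim that two orbits that follow different blocks within $6a$ are $(\tau,6a)$-separated. If the types agree, this holds because $\e/5-12a>6a$. Suppose that the types are $q<q'$. On the interval $[qn+T,(q+1)n)$, the first orbit has $\psi$-average at most $2/10$, while the second has $\psi$-average at least $8/10$. So they are more than $6a$ apart at some time.

Concatenating $\ell$ blocks by Proposition \ref{p.concat}(i), we obtain
\[
\big(Q\eta^2e^{(Q+1)nh}\big)^\ell\le s_{\ell\tau}(M,6a).
\]
Letting $\ell\to\infty$ gives $Q\eta^2\le e^{2Th}$, contradicting \eqref{e.Q}. For positive exponents, apply this argument to $f^{-1}$. \qed

\subsection{Proof of items (2)--(4)}

Almost every ergodic component of an mme is an mme. Hence the mme's are the convex combinations of those of $\mu^-$, $\mu^+$ that exist. The remaining items rest on the following lemma.

\begin{lemma}[An open thin set]\label{l.open}
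Suppose that $\mu^+$ exists. For every $\eta>0$ there are $m$ and an open $(m,\eta)$-thin set $O$ with $\mu^+(O)>1/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.nosens}, $f$ is forward sensitive. Let $\theta=\chic(\mu^+)/2$, and let $r\le\delta/2$ be $\theta$-fine. Call $k\ge1$ a \emph{record} of $x$ if
\[
\varphi_k(x)-k\theta>\varphi_j(x)-j\theta\quad\text{for }0\le j<k .
\]
This is an open condition on $x$, and $\mu^+$-almost every point has infinitely many records.

If $k$ is a record of $x$, then \eqref{e.dist} for $f^{-1}$ shows that the first $k$ backward iterates of a center curve of length $r$ through $f^k(x)$ have length at most $r$. So $x\in\cU_k(r,\delta/2)$. The open set $O$ of points with at least $J$ records in $[1,m]$ is therefore contained in $R(m,J,r)$. First choose $J$ large, using Lemma \ref{l.thin}, and then choose $m$ large.
\end{proof}

\begin{proof}[Proof of item (2)]
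Let $\mu$ be an accumulation point of $(\nu_j)$. It is an mme by (E4). Suppose that $\mu^+$ has weight $2\omega>0$ in $\mu$. Take $O$ and $m$ from Lemma \ref{l.open} with $\eta=\eta(\omega)$. Then $\mu(O)>\omega$. Since $O$ is open, $\nu_j(O)>\omega$ for infinitely many $j$. For these $j$, Proposition \ref{p.loss}(b) gives $h_{\nu_j}(f)\le h-1/m$, a contradiction. Hence $\mu=\mu^-$. The other case is symmetric.
\end{proof}

\begin{proof}[Proof of item (3)]
If $\alpha=\chic(\mu^\pm)$, then $\cL(\alpha)$ has full measure for $\mu^\pm$, and hence has entropy $h$.

Suppose that $\alpha$ is not the exponent of an ergodic mme. For every $\theta>0$, each point of $\cL(\alpha)$ lies in $X_n(\alpha,\theta)$ for all large $n$. By (E1), it suffices to show that $\gr(X_n(\alpha,\theta))<h$ for small $\theta$. By \eqref{e.reverse} and (E2), we may assume $\alpha\le0$. Then $X_n(\alpha,\theta)\subset A_n(\theta)$.

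At most one mme $\mu$ has $\chic(\mu)=\alpha$. If there is one, then $\mu\ne\mu^-$, so $\mu^+$ has some weight $2\omega>0$ in it. Take $O$ and $m$ as in the preceding proof, so that $\mu(O)>\omega$. If there is none, take $O=\emptyset$, $m=1$, and $\omega=1/2$.

The points of $X_n(\alpha,\theta)$ with $V_n(x,O)\ge\omega n$ have growth rate at most $h-1/m+2\theta\dim M$, by Proposition \ref{p.loss}(a). The other points have their empirical measures in the closed convex set
\[
\{\nu\colon|\chic(\nu)-\alpha|\le\theta,\ \nu(O)\le\omega\}.
\]
For small $\theta$ this set contains no mme. By (E3) and (E4), these points also have growth rate less than $h$.
\end{proof}

\begin{proof}[Proof of item (4)]
Lemma \ref{l.growth} gives $\hu(f)\le h$. Suppose that $\mu^-$ exists. Its typical points lie in $A_n(\theta)$ for all large $n$. By (E1) and Lemma \ref{l.shadow}, $h\le\hu(f)+2\theta\dim M$ for every $\theta>0$. So $\hu(f)=h$.

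Suppose that $\mu^-$ does not exist, so that $\mu^+$ is the only mme. Take $O$ and $m$ from Lemma \ref{l.open} with $\eta=\eta(1/2)$, and let $X_n=\{x\colon V_n(x,O)<n/2\}$. No mme satisfies $\nu(O)\le1/2$, so $\gr(X_n)<h$ by (E3) and (E4). For every plaque $\Delta$, \eqref{e.Ns} and Lemma \ref{l.visits} give
\[
N_n(\Delta)\le s_n(X_n,\e/4)+Ce^{n(h-1/m)} .
\]
Hence $\hu(f)<h$. The assertion for $\mu^+$ is symmetric. The last assertion follows because at least one of the two measures exists.
\end{proof}

\section{Proofs of the Main Theorem and of the corollaries}\label{s.cor}

\subsection{Proof of the Main Theorem}

Under (M) and $\cL(0)\neq M$, Theorem \ref{t.A} gives $\htop(f,\cL(0))<\htop(f)$. Items (1), (3), and (4) of Theorem \ref{t.B} describe the maxima. These hypotheses hold on $\BM$. For that class, the Main Theorem of \cite{DGZ} states that
\[
0<\htop(f,\cL(0))=\lim_{\alpha\nearrow0}\cH(\alpha)=\lim_{\alpha\searrow0}\cH(\alpha),
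\]
which completes \eqref{e.main}. \qed

\subsection{Proof of Corollary \ref{c.C}}

Following \cite[Section 1.2]{BCS}, a set $P$ is a \emph{$(\lambda,\xi)$-Pesin block} if there are a splitting $E^{\rm s}\oplus E^{\rm u}$ along the orbits of its points and a constant $C$ such that
\[
\max\big\{\|Df^k|_{E^{\rm s}(f^n(y))}\|,\|Df^{-k}|_{E^{\rm u}(f^n(y))}\|\big\}\le Ce^{-\lambda k+\xi|n|}
\]
for all $y\in P$, $n\in\mathbb Z$, and $k\ge0$. The map $f$ is \emph{strongly positively recurrent} if there is $\lambda>0$ with the following property: for every $\xi>0$, some Borel $(\lambda,\xi)$-Pesin block has measure bounded away from zero for all ergodic measures with entropy close enough to $h$.

Take $\lambda>0$ smaller than the exponential rates of the strong bundles, and such that $|\chic(\mu)|>2\lambda$ for the ergodic mme's $\mu$. Let $b=\max|\phic|$. Given $\xi>0$, take $\zeta>0$ with $4b\zeta\le\min\{\lambda,\xi\}$.

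Suppose that $\mu^-$ exists. Choose $N$ such that the open set $O=\{\varphi_N<-2\lambda N\}$ satisfies $\mu^-(O)>1-\zeta/4$. By Theorem \ref{t.B}(2), the same inequality holds for all ergodic $\nu$ with $\chic(\nu)\le0$ and entropy close enough to $h$. Let $P^-$ be the set of points $y$ with
\[
V_n(y,M\setminus O)\le\zeta n\quad\text{and}\quad\overline V_n(y,M\setminus O)\le\zeta n\qquad\text{for all }n\ge1 .
\]
The maximal ergodic inequality gives $\nu(P^-)>1/2$.

For $y\in P^-$, the interval $[n,n+k)$ contains at most $2\zeta(|n|+k+1)$ times at which the orbit of $y$ is outside $O$. Moreover, $\varphi_k$ differs from $\sum_{t<k}N^{-1}\varphi_N\circ f^t$ by at most $bN$. Therefore
\[
\varphi_k(f^n(y))\le-2\lambda k+4b\zeta(|n|+k+1)+bN\le-\lambda k+\xi|n|+\lambda+bN .
\]
So $P^-$ is a $(\lambda,\xi)$-Pesin block for $E^{\rm s}=E^{\rm ss}\oplus E^{\rm c}$ and $E^{\rm u}=E^{\rm uu}$. Define $P^+$ symmetrically, and take $P^\pm=\emptyset$ if $\mu^\pm$ does not exist. The two sets lie on different orbits. By Theorem \ref{t.B}(2), $P^-\cup P^+$ is the required block.

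Assume now that $Df$ is H\"older continuous. Note that $h\ge\hu(f)>0$. By \cite[Section 1.4 and Theorem E]{BCS}, every ergodic mme $\mu$ of a strongly positively recurrent $C^{1+}$ diffeomorphism with positive entropy has a period $p\ge1$ such that the $f^p$-ergodic components of $\mu$ have exponential decay of correlations under $f^p$. Theorem \ref{t.B}(1) applies to $f^p$, so these components all coincide with $\mu$. Exponential decay for $f^p$ implies exponential decay for $f$. \qed

\subsection{Proof of Corollary \ref{c.D}}

Crovisier and Potrie \cite[Theorem C]{CPot} provide an open and dense subset of $\PH$ in which every map has a proper quasi-attractor, or is Anosov, or satisfies (M). A map in $\mathrm{RT}^1(M)$ is transitive and has saddles of different indices, which excludes the first two options. It also has $\cL(0)\ne M$. Hence Theorems \ref{t.A} and \ref{t.B} and Corollary \ref{c.C} apply. \qed

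\appendix
\section{Topological entropy}\label{app}

For a sequence $(X_n)_n$ of subsets of $M$, define
\[
\gr(X_n)=\lim_{\sigma\to0}\limsup_{n\to\infty}\frac1n\log s_n(X_n,\sigma)\in[-\infty,h].
\]
We use the following standard facts.
\begin{itemize}
\item[(E1)] If every point of $Y$ lies in $X_n$ for all large $n$, then $\htop(f,Y)\le\gr(X_n)$. Indeed, entropy is countably stable and is bounded by the upper capacity entropy \cite[Section 11]{P}. If, in addition, $\nu(Y)=1$ for an invariant probability $\nu$, then $h_\nu(f)\le\htop(f,Y)$ by \cite[Theorem 1]{B73}.
\item[(E2)] $\gr(X_n\cup X_n')=\max\{\gr(X_n),\gr(X_n')\}$. The growth rate of $(X_n)_n$ for $f$ equals that of $(f^n(X_n))_n$ for $f^{-1}$. Both facts are immediate from the definition.
\item[(E3)] Let $\mathcal K$ be a closed convex set of probability measures containing $\frac1n\sum_{j<n}\delta_{f^j(x)}$ for all $n\geq1$ and $x\in X_n$. Then $\gr(X_n)$ is at most the supremum of $h_\nu(f)$ over the invariant measures $\nu\in\mathcal K$. This is Misiurewicz's construction in the proof of the variational principle \cite[Theorem 8.6]{W}.
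\item[(E4)] Every $f\in\PH$ is entropy expansive \cite{DFPV,LVY}. Hence $\nu\mapsto h_\nu(f)$ is upper semicontinuous, and it attains its supremum on every nonempty closed set of invariant measures.
\end{itemize}

\end{document}
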